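\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\Er}{\mathcal E}
\newcommand{\Rl}{\mathcal R_\lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\allowdisplaybreaks

\title[It\^o's equation at the endpoint]{On It\^o's equation with a drift at the
Ladyzhenskaya--Prodi--Serrin endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
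\subjclass[2020]{60H10, 60H50, 35K67, 37H15}
\keywords{Singular drift, inverse square potential, weighted estimate, strong solution,
pathwise uniqueness}

\begin{abstract}
We study the equation
\[dX_t=b(t,X_t)\,dt+dW_t\quad\text{in }\R^d,\qquad b\in L^\infty_tL^d_x,\]
at the endpoint of the critical Ladyzhenskaya--Prodi--Serrin line. We prove weighted
estimates for two solutions driven by the same noise when $\nabla b$ is of inverse square
type.

We deduce that strong solvability fails at this endpoint in every dimension $d\ge2$, even
for a divergence free drift that is smooth for $t>0$. In the plane it fails, from every
starting point, for a time independent drift of arbitrarily small $L^2$ norm. Thus Krylov's
theorem on drifts in $L^d(\R^d)$, $d\ge3$, does not extend to $d=2$. Both examples have a
weak solution that is unique in law. We also prove strong well-posedness for every
$b\in L^{2,1}(\R^2)$, and no larger Lorentz space $L^{2,q}$ has this property.
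\end{abstract}
\maketitle

\section{Introduction}

\subsection{A weighted estimate for the two-point motion}
Let $W$ be a Brownian motion in $\R^d$, $d\geq2$, and consider It\^o's equation
\begin{equation}\label{sde}
X_t=x+\int_0^tb(\sigma,X_\sigma)\,d\sigma+W_t,\qquad t\ge0.
\end{equation}
We call $(X,Y,W)$ a \emph{pair from $(x,y)$} if $X$ and $Y$ solve \eqref{sde}, starting from
$x$ and $y$, with the same $W$ (see Definition \ref{def}). A drift of size $|x|^{-1}$ has the
same scaling as the noise. Its gradient then acts on $X-Y$ as an inverse square potential.

Our goal is to decide whether $b\in L^\infty_tL^d_x$ guarantees a strong solution of
\eqref{sde}. This is the endpoint left by the work of Krylov--R\"ockner \cite{KR}, Krylov
\cite{Kr2} and R\"ockner--Zhao \cite{RZ2}; see Remark \ref{history}. We approach it with
weighted estimates; compare those that Bhimani--Haque--Ikeda \cite{BHI} proved for the heat semigroup of
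$-\Delta+a|x|^{-2}$.

Our planar model is
\begin{equation}\label{bstar}
b_*(x)=\zeta(x)\,\frac{-2x+\gamma x^\perp}{|x|^2\log(1/|x|)},\qquad b_*(0)=0 .
\end{equation}
Here $x^\perp=(-x_2,x_1)$, and $\zeta:\R^2\to[0,1]$ is smooth and radial, with $\zeta=1$ for
$|x|\le r_0$ and $\zeta=0$ for $|x|\ge2r_0$. Put
\[
\omega(r)=\frac1{\log\big(1/\min(r,r_0)\big)}\quad(r>0),\qquad\omega(0)=0 .
\]
The basic estimate is the following.

\begin{theorem}\label{T1}
There are $\gamma>0$ and $r_*\in(0,\frac14)$ with the following property. Let
$0<r_0\le r_*$, $x\ne y$ and $|x|+|y|<r_0$. Then every pair from $(x,y)$ with drift $b_*$
satisfies, for all $T>0$,
\begin{equation}\label{main}
\E\,\omega\Big(\sup_{t\le T}|X_t-Y_t|\Big)\ \ge\
\frac1{32}\Big(\E\,\omega(|X_T|)^2-\omega(|x|+|y|)^2\Big).
\end{equation}
\end{theorem}

\begin{remark}\label{R1} Three features of Theorem \ref{T1} matter below.
\begin{enumerate}
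\item The right side of \eqref{main} does not tend to zero as $x,y\to0$. So solutions
separate however close their starting points are.
\item\label{R1b} For $1<q<\infty$,
\[
\|b_*\|_{L^{2,q}}^q\lesssim_{q,\gamma}\int_0^{2r_0}\frac{dr}{r\log^q(1/r)},
\]
which tends to $0$ with $r_0$. On the other hand $b_*\notin L^{2,1}$.
\item\label{R1c} In the variable $s=\log(1/|x|)$, the radial part of the generator near the
origin is
\[
\frac1{2|x|^2}\Big(\partial_s^2+\frac4s\partial_s\Big)
=\frac1{2|x|^2}\,s^{-2}\Big(\partial_s^2-\frac2{s^2}\Big)s^2 .
\]
This is an inverse square operator, and the weight $s^{-m}$ is a strict supersolution exactly
for $0<m<3$. The square in \eqref{main} is the choice $m=2$.
\end{enumerate}
\end{remark}

\begin{remark} We describe the ideas of the proof and their sources.
\begin{enumerate}
\item The proof has features in common with \cite{BHI}, though none of its theorems is invoked. The inverse
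square term is kept in the operator, and power weights are chosen in the window fixed by its
indicial roots. The $(x,y)$ space is cut into regions according to the position of the two
points relative to the singularity. Lorentz spaces handle the borderline case. Here the
window is that of Remark \ref{R1}\eqref{R1c}, and the regions are those of Lemma
\ref{expansion}.
\item The potential acting on $X-Y$ has mean zero in the angle. Its effect appears at second
order, as a positive inverse square potential. We extract it with correctors, as in the
expansions of Lyapunov exponents in \cite{APW}. Lyapunov functions for the two-point motion
of smooth flows go back to \cite{BS}.
\item The new ingredient is a corrector that remains valid when a particle hits the
singularity. It rests on an exact formula for the drift of $\log(|X|+|Y|)$; see
\eqref{dlogR}.
\end{enumerate}
\end{remark}

\subsection{It\^o's equation with a critical drift}
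If $X$ solves \eqref{sde}, then $\lambda^{-1}X_{\lambda^2t}$ solves it with the drift
$\lambda b(\lambda^2t,\lambda x)$. The norm of $L^q_tL^p_x$ is invariant under this change
exactly when
\begin{equation}\label{LPS}
\frac dp+\frac2q=1 .
\end{equation}
This is the critical Ladyzhenskaya--Prodi--Serrin line. We are concerned with its endpoint
$(p,q)=(d,\infty)$.

\begin{definition}\label{def}
A \emph{weak solution} from $x$ consists of a filtered probability space, a Brownian motion
$W$ for that filtration, and a continuous adapted process $X$, such that almost surely
$\int_0^t|b(\sigma,X_\sigma)|\,d\sigma<\infty$ and \eqref{sde} holds for all $t$.
\begin{itemize}
\item[--] It is \emph{strong on $[0,T]$} if $(X_t)_{t\le T}$ is adapted to the completed
filtration of $W$. It is \emph{strong} if this holds for all $T$.
\item[--] \emph{Uniqueness in law} holds from $x$ if $X$ has the same law for all weak
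solutions from $x$.
\item[--] A \emph{pair} consists of two weak solutions with the same filtration and the same
$W$. \emph{Pathwise uniqueness} holds from $x$ if $X=Y$ almost surely for every pair from
$(x,x)$.
\end{itemize}
\end{definition}

\begin{remark}\label{history} The earlier results closest to ours are as follows.
\begin{enumerate}
\item \emph{Subcritical drifts.} Strong well-posedness for bounded $b$ is due to Zvonkin
\cite{Zv} and Veretennikov \cite{Ve}. Krylov and R\"ockner \cite{KR} proved it for
$d/p+2/q<1$.
\item \emph{Critical drifts.}
\begin{enumerate}
\item Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM} treated \eqref{LPS} for almost every
starting point. Nam \cite{Nam} treated the smaller space $L^{q,1}_tL^p_x$.
\item Krylov constructed weak solutions for time independent $b\in L^d$ in \cite{Kr1}. He
proved strong well-posedness for such $b$ when $d\ge3$ in \cite{Kr2}.
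\item For $d\ge3$, R\"ockner and Zhao \cite{RZ2} constructed strong solutions under
\eqref{LPS} with $d<p<\infty$, and for $b\in C_tL^d_x$. For divergence free
$b\in L^\infty_tL^d_x$ they obtained weak solutions \cite{RZ1}.
\item For $d\geq 3$, strong solutions are also known under smallness conditions in Morrey
and form-bounded classes \cite{Kr3,KM}.
\end{enumerate}
To our knowledge, two cases remained open: general $b\in L^\infty_tL^d_x$, and
$b\in L^2(\R^2)$ even when $b$ is small and independent of time.
\item \emph{Weak solutions that are not strong.} Tsirelson's example \cite{Ts} has a path
dependent drift. The examples of Le Jan and Raimond \cite{LR} have rough multiplicative
noise. Hess-Childs and Rowan \cite{HR} give examples with additive noise and drifts in
$L^\infty_tC^\alpha_x$, $\alpha<0$.
\end{enumerate}
\end{remark}

\subsection{Strong solutions at the endpoint}
We start with the positive result.

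\begin{theorem}[Well-posedness in $L^{2,1}$]\label{T2}
Let $d=2$, and let $b\in L^{2,1}(\R^2)$ be independent of time. From every starting point,
\eqref{sde} has a strong solution and pathwise uniqueness holds.
\end{theorem}

The next theorem shows that this is sharp.

\begin{theorem}[Nonexistence of strong solutions in the plane]\label{T3}
Let $d=2$ and $b=b_*$, with $\gamma$ as in Theorem \ref{T1} and $r_0$ sufficiently small.
Then, from every $x\in\R^2$:
\begin{enumerate}
\item a weak solution exists and is unique in law;
\item pathwise uniqueness fails, and no weak solution is strong.
\end{enumerate}
From $x=0$, no weak solution is strong on any interval $[0,T]$, $T>0$.
\end{theorem}

\begin{remark} Theorem \ref{T3} has the following consequences.
\begin{itemize}
\item[--] The drift $b_*$ is compactly supported, smooth off one point, and as small as we
like in $L^2$. So the theorem of \cite{Kr2} and the $C_tL^d_x$ theorem of \cite{RZ2} are
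false for $d=2$.
\item[--] By Theorem \ref{T2} and Remark \ref{R1}\eqref{R1b}, for $1\le q\le\infty$, all
drifts in $L^{2,q}(\R^2)$ admit strong solutions if and only if $q=1$.
\item[--] For $d\ge3$ put $b(x)=(b_*(x_1,x_2),0)$. Then
$\sup_x r^{2-d}\int_{B_r(x)}|b|^2\to0$ as $r\to0$. There is no strong solution, since
freezing $W^3,\dots,W^d$ would give one in the plane. So a vanishing Morrey condition with
exponent $2$ is insufficient in every dimension. Small Morrey norm with an exponent larger
than $2$ is covered by \cite{KM}.
\end{itemize}
\end{remark}

Finally, if the drift may depend on time, the endpoint fails in all dimensions.

\begin{theorem}[Nonexistence of strong solutions for $L^\infty_tL^d_x$]\label{T4}
For every $d\ge2$ there is a divergence free $V\in C_c^\infty(\R^d;\R^d)$ such that
\[
b(t,x)=t^{-1/2}\,V(x/\sqrt t)
\]
has the following properties. From $x=0$, equation \eqref{sde} has a weak solution, unique in
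law. Pathwise uniqueness fails, and no weak solution is strong on any interval $[0,T]$,
$T>0$.
\end{theorem}

\begin{remark}\
\begin{itemize}
\item[--] Here $\|b(t)\|_{L^d}=\|V\|_{L^d}$ for all $t>0$. So continuity in time cannot be
replaced by boundedness in \cite{RZ2}, and the weak solutions of \cite{RZ1} need not be
strong.
\item[--] The same drift satisfies $|b|\lesssim(|x|+\sqrt t)^{-1}$. It lies in
$L^{q,\infty}_tL^p_x$ for every $(p,q)$ on the line \eqref{LPS}.
\item[--] In contrast with Theorem \ref{T3}, the norm of $V$ is not small, and the statement
concerns only the starting point $0$.
\end{itemize}
\end{remark}

Section \ref{S2} lists standard facts. Section \ref{S3} contains the weighted estimates and
the proof of Theorem \ref{T1}. The well-posedness statements, including Theorem \ref{T2}, are
in Section \ref{S4}. Theorems \ref{T3} and \ref{T4} are proved in Section \ref{S5}.

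\section{Preliminaries}\label{S2}

\noindent\textbf{Notations}: We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$. The norms of
$L^p$ and $L^{p,q}$ are $\|\cdot\|_p$ and $\|\cdot\|_{p,q}$. The ball of radius $r$ about $0$
is $B_r$, and $\mathcal L=\frac12\Delta+b\cdot\nabla$. We identify $\R^2$ with $\C$, so that
$(dW)^2=0$ and $dW\,d\overline W=2\,dt$. We fix a smooth $\theta:\R^2\to[0,1]$ that vanishes
on $B_{1/2}$ and equals $1$ outside $B_1$, and set $\theta_\delta=\theta(\cdot/\delta)$.

\subsection{Lorentz spaces}
On $\R^2$ we use the following facts; see \cite{ON}. The spaces $L^{2,1}$ and $L^{2,\infty}$
are normable, $L^{2,1}\subset L^2$, and $C_c^\infty$ is dense in $L^{2,1}$. Moreover
$|x|^{-1}\in L^{2,\infty}$, and
\begin{equation}\label{lor}
\begin{gathered}
\|fg\|_1\lesssim\|f\|_{2,1}\|g\|_{2,\infty},\qquad
\|f\|_{2,1}\lesssim\|f\|_1^{1/2}\|f\|_\infty^{1/2},\\
\|f\|_{2,1}\sim\int_0^\infty|\{|f|>t\}|^{1/2}\,dt .
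\end{gathered}
\end{equation}

\subsection{Resolvent kernel estimate}
On $\R^2$, the operator $\Rl=(\lambda-\frac12\Delta)^{-1}$ is convolution with
$G_\lambda(x)=\pi^{-1}K_0(\sqrt{2\lambda}\,|x|)$. The usual bounds for the Bessel function
give
\begin{equation}\label{ker}
|\nabla G_\lambda(x)|\lesssim\frac{e^{-\sqrt\lambda|x|}}{|x|}\quad(\lambda>0),\qquad
G_\lambda(x)\lesssim\Big(1+\log_+\frac1{|x|}\Big)e^{-|x|}\quad(\lambda\ge1).
\end{equation}
Hence, by the Hardy--Littlewood--Sobolev inequality, \eqref{lor} and Plancherel's theorem,
\begin{align}
\|\nabla\Rl g\|_6&\lesssim\|g\|_{3/2}&&(\lambda>0),\label{hls}\\
\|\Rl g\|_{C^1}+\|\nabla^2\Rl g\|_2&\lesssim\|g\|_{2,1}&&(\lambda\ge1),\label{c1}
\end{align}
with constants independent of $\lambda$. Also $\Rl$ maps $L^{3/2}$ into
$W^{2,3/2}\subset C^{2/3}_b$.

\subsection{Weak and strong solutions}
By the Yamada--Watanabe theorem \cite{YW}, weak existence and pathwise uniqueness give a
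strong solution. We also need the following simple case of Cherny's converse \cite{Ch}.

\begin{lemma}\label{cherny}
Suppose that uniqueness in law holds from $x$. Suppose also that some pair from $(x,x)$ has
$\Pb(X\not\equiv Y\text{ on }[0,T])>0$. Then no weak solution from $x$ is strong on $[0,T]$.
\end{lemma}
\begin{proof}
By \eqref{sde}, $W$ is a measurable function of $X$, so the law of $(X,W)$ is unique. If one
solution satisfied $X|_{[0,T]}=\Theta(W)$ almost surely for a Borel map $\Theta$, then every
solution would. This would force $X=Y$ on $[0,T]$.
\end{proof}

Suppose that triples $(X^n,Y^n,W^n)$ converge in law in $C([0,\infty))$, and that $W^n$ is a
Brownian motion for the filtration of the $n$th triple. Then the limit has the same property,
because independence passes to the limit. We use this without further comment.

\section{Weighted estimates for the two-point motion}\label{S3}

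We first prove a weighted bound for one solution. We then compute the generator of a pair in
two regions, and build from it a Lyapunov function.

Put $k=-2+i\gamma$ and $\ell_x=\log(1/|x|)$, so that $b_*(x)=k\zeta(x)/(\bar x\,\ell_x)$.
Throughout this section we assume
\begin{equation}\label{standing}
\log\frac1{2r_0}\ge|k|^2\ge16 .
\end{equation}
Implicit constants are absolute. In particular they do not depend on $\gamma$ or $r_0$. By
\eqref{standing},
\begin{equation}\label{bsize}
|b_*(x)|\le|x|^{-1},\qquad-\tfrac18\le x\cdot b_*(x)\le0 .
\end{equation}

\begin{lemma}\label{onepoint}
Let $b=\vartheta b_*$ with $0\le\vartheta\le1$ Borel. Every weak solution from $x$ satisfies
\begin{equation}\label{occ}
\E\int_0^t|X_\sigma|^{-3/2}\,d\sigma\le16\,(|x|^2+2t)^{1/4}.
\end{equation}
In particular $X$ spends zero time at the origin. Moreover, with $e_x=x/|x|$,
\begin{equation}\label{dabs}
d|X|=e_X\cdot dW+\Big(\frac1{2|X|}+e_X\cdot b(X)\Big)dt .
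\end{equation}
\end{lemma}
\begin{proof}
Since $x\cdot b\le0$, It\^o's formula gives $\E|X_t|^2\le|x|^2+2t$. Let
$\phi=(|x|^2+\delta^2)^{1/4}$. Then $\Delta\phi\ge\frac14\phi^{-3}$ and
$\nabla\phi=\frac12x\phi^{-3}$, so $\mathcal L\phi\ge\frac1{16}\phi^{-3}$ by \eqref{bsize}.
It\^o's formula and monotone convergence as $\delta\downarrow0$ give \eqref{occ}.

For \eqref{dabs}, apply It\^o's formula to $\phi^2$. We have $|\nabla\phi^2|\le1$ and
$|\Delta\phi^2|\le2/|x|$. By \eqref{occ} and \eqref{bsize}, dominated convergence applies as
$\delta\to0$.
\end{proof}

From now on $b=b_*$. For $x\ne y$ with $|x|+|y|\le r_0$, set
\[
R=|x|+|y|,\qquad D=x-y,\qquad s=\log\frac1R,\qquad\rho=\log\frac1{|D|},\qquad
\varepsilon=\frac{|D|}R ,
\]
\[
Q=\frac{4xy\overline D}{R^2D},\qquad N=\frac{\varepsilon^2}{|x||y|},\qquad
\Er=\frac1{s^2R^2}+\frac Ns .
\]
Thus $\varepsilon\le1$ and $\rho\ge s\ge|k|^2$. Since
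$R^2-4|x||y|=(|x|-|y|)^2\le|D|^2$,
\begin{equation}\label{elem}
0\le\frac1{|x||y|}-\frac4{R^2}\le N,\qquad0\le1-|Q|\le\varepsilon^2,\qquad
\frac{4\varepsilon^2}{R^2}\le N .
\end{equation}
The generator of a pair is
\[
\G=\tfrac12\sum_{j=1}^2(\partial_{x_j}+\partial_{y_j})^2+b(x)\cdot\nabla_x+b(y)\cdot\nabla_y .
\]
We compute it where $xy\ne0$. Every function to which we apply It\^o's formula is a smooth
function of $(x,y,R)$ on $\{x\ne y,\ 0<R<1\}$. By Lemma \ref{onepoint}, It\^o's formula
therefore holds with drift given by $\G$ for as long as $X\ne Y$, including across visits to
the origin.

The coefficients that arise are
\[
\Lambda=\frac{b(x)-b(y)}D,\quad
\beta=-\frac2R\Big(\frac1{|x|\ell_x}+\frac1{|y|\ell_y}\Big),\quad
v=\frac{\bar e_x+\bar e_y}R,\quad w=\frac1x+\frac1y .
\]

\begin{lemma}\label{expansion}
We have $|v|^2=\frac1{|x||y|}-N$ and $|v|^2\le4R^{-2}$. Moreover,
\begin{gather}
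\Lambda=-\frac{4kQ}{sR^2}+O(|k|\Er),\qquad\beta=-\frac8{sR^2}+O(\Er),\label{e1}\\
Q\Big(\frac{b(x)}x+\frac{b(y)}y\Big)=\frac{8kQ}{sR^2}+O(|k|\Er),\qquad
w\bar v=\frac8{R^2}+O(N).\label{e2}
\end{gather}
\end{lemma}
\begin{proof}
Write $e_x\bar e_y=e^{i\varphi}$. Then $R^2|v|^2=2(1+\cos\varphi)$ and
$R^2-|D|^2=2|x||y|(1+\cos\varphi)$. This gives both claims about $|v|^2$. Also
\begin{equation}\label{wv}
w\bar v=\frac{1+\cos\varphi}{|x||y|}+i\,\frac{(|x|-|y|)\sin\varphi}{R|x||y|}.
\end{equation}

\emph{Region $\varepsilon>\frac12$.} Here $4R^{-2}\le(|x||y|)^{-1}\le4N$. Since
$\ell_x,\ell_y\ge s$,
\[
|\Lambda|\le\frac{2|k|}{s|x||y|},\qquad|\beta|\le\frac2{s|x||y|},\qquad
\Big|Q\Big(\frac{b(x)}x+\frac{b(y)}y\Big)\Big|\le\frac{4|k|}{s|x||y|},
\]
and $|w\bar v|\le3(|x||y|)^{-1}$. So in each of the four formulas, both the left side and the
main term are bounded by the stated error.

\emph{Region $\varepsilon\le\frac12$.} Here $|x|=\frac R2(1+u)$ and $|y|=\frac R2(1-u)$ with
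$|u|\le\varepsilon$. Hence
\[
\frac1{\ell_x},\ \frac1{\ell_y}=\frac1s+O(s^{-2}),\qquad
\frac1{\ell_x}-\frac1{\ell_y}=O(\varepsilon s^{-2}).
\]
We have the identity
\[
\Lambda=-\frac k{\ell_x}\,\frac{\overline D}{D\bar x\bar y}
+\frac k{\bar yD}\Big(\frac1{\ell_x}-\frac1{\ell_y}\Big),\qquad
\frac{\overline D}{D\bar x\bar y}=\frac{4Q}{R^2|Q|^2}.
\]
With \eqref{elem}, this gives the formula for $\Lambda$. The formula for $\beta$ follows from
$\beta=-2(s|x||y|)^{-1}+O(s^{-2}R^{-2})$ and \eqref{elem}.

Next, $b(x)/x=k/(|x|^2\ell_x)$ and $|x|^{-2}+|y|^{-2}=8R^{-2}(1+O(\varepsilon^2))$. This
gives the first formula in \eqref{e2}. Finally
$1-\cos\varphi\le|D|^2/(2|x||y|)\le8\varepsilon^2$, so $|\sin\varphi|\le4\varepsilon$. Now
\eqref{wv} and \eqref{elem} give the second formula in \eqref{e2}.
\end{proof}

Along a pair, $d\log D=\Lambda\,dt$. By \eqref{dabs} and the formula for $|v|^2$,
\begin{equation}\label{dlogR}
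-ds=d\log R=\re(v\,dW)+\Big(\frac N2+\beta\Big)dt .
\end{equation}
Consequently, for $j>0$,
\begin{equation}\label{Gs}
\G s^{-j}=js^{-j-1}\Big(\frac N2+\beta\Big)+\frac{j(j+1)}2s^{-j-2}|v|^2 .
\end{equation}
The next lemma removes the oscillating part of $\G\log|D|=\re\Lambda$.

\begin{lemma}\label{corrector}
Let $P=kQ/s$ and
\[
\chi=-\frac12\re P+\frac\gamma{2s}\im P-\frac1{16}\re(P^2).
\]
Then $|\chi|\le1$, and there is an absolute constant $C_0$ such that
\begin{equation}\label{gain}
\G\big(\log|D|+\chi\big)\ge\frac{2|k|^2}{s^2R^2}-C_0|k|\Er .
\end{equation}
\end{lemma}
\begin{proof}
The bound on $\chi$ follows from $|P|\le|k|/s\le\frac14$. From \eqref{dlogR} and $(dW)^2=0$,
\[
d\log Q=(w-v)\,dW-\bar v\,d\overline W
+\Big(\frac{b(x)}x+\frac{b(y)}y-N-2\beta-2i\im\Lambda\Big)dt .
\]
By Lemma \ref{expansion} and \eqref{elem}, both $|v|^2$ and $(w-v)\bar v$ equal
$4R^{-2}+O(N)$. Hence
\begin{align*}
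(d\log Q)^2&=-4(w-v)\bar v\,dt=\big(-16R^{-2}+O(N)\big)dt,\\
d\log Q\,d\log R&=\big((w-v)\bar v-|v|^2\big)dt=O(N)\,dt .
\end{align*}
Let $j,m\in\{1,2\}$. By \eqref{Gs} and \eqref{e1}, $\G s^{-j}=O(s^{-j}\Er)$. We use
\eqref{e1} and \eqref{e2}, together with $k+2=i\gamma$, $N\le s\Er$ and $|k|\le s$. The result
is
\[
\G(s^{-j}Q^m)=\frac{8Q^m}{s^jR^2}\Big[-m^2+im\Big(\frac\gamma s+\im P\Big)\Big]
+O(s^{1-j}\Er).
\]
Since $s\ge|k|^2$, we have $|k|^3s^{-3}R^{-2}\le|k|\Er$ and $|k|^2s^{-1}\Er\le\Er$.
Therefore, up to errors $O(|k|\Er)$,
\begin{align*}
\G\log|D|&=-\frac4{R^2}\re P,\\
\G\Big(-\frac12\re P\Big)&=\frac4{R^2}\Big[\re P+\frac\gamma s\im P+(\im P)^2\Big],\\
\G\Big(\frac\gamma{2s}\im P\Big)&=-\frac{4\gamma}{sR^2}\im P,\\
\G\Big(-\frac1{16}\re(P^2)\Big)&=\frac2{R^2}\re(P^2).
\end{align*}
The right sides add up to $2|P|^2/R^2$. By \eqref{elem}, this differs from
$2|k|^2s^{-2}R^{-2}$ by at most $|k|^2s^{-2}N\le\Er$.
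\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
\emph{Step 1: a supermartingale.} By \eqref{elem},
$\beta\ge-2(s|x||y|)^{-1}\ge-\frac2s(4R^{-2}+N)$. So \eqref{dlogR} gives
\[
\G(-\log s)=\frac1s\Big(\frac N2+\beta\Big)+\frac{|v|^2}{2s^2}\ge\frac N{4s}-\frac8{s^2R^2}.
\]
Put $A=4(C_0|k|+1)$, and fix $\gamma$ so large that $|k|\geq4$ and $2|k|^2\ge C_0|k|+8A$.
Define
\[
H=\rho-\chi+A\log s .
\]
By \eqref{gain} and the preceding inequality,
\begin{equation}\label{GH}
\G H\le-N/s .
\end{equation}
Choose $r_*$ so small that \eqref{standing} holds and $1\le A\log s\le s-1$ for $R\le r_*$.
Then $\rho\le H\le2\rho$. Since $t\mapsto1/t$ is convex,
\begin{equation}\label{GV}
\G(H^{-1})\ge-H^{-2}\,\G H\ge\frac N{4s\rho^2}.
\end{equation}

\emph{Step 2: comparison with the weight $s^{-2}$.} By \eqref{Gs} and Lemma \ref{expansion},
after decreasing $r_*$,
\[
\G s^{-2}\le2s^{-3}\Big(\frac N2-\frac8{sR^2}+\frac6{sR^2}+O(\Er)\Big)
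\le2s^{-3}\Big(N-\frac1{sR^2}\Big).
\]
If $\rho>2s$, then $\varepsilon<e^{-s}$ and $N\le16e^{-2s}R^{-2}\le(sR^2)^{-1}$. So
$\G s^{-2}\le0$ in this case. If $\rho\le2s$, then $\G s^{-2}\le8N/(s\rho^2)$. In both cases
\eqref{GV} yields
\begin{equation}\label{sub}
\G\Big(H^{-1}-\frac1{32}s^{-2}\Big)\ge0 .
\end{equation}

\emph{Step 3: optional stopping.} Let $\tau$ be the minimum of $T$ and the first time at
which $R=r_0$. For large $n$, let $\tau_n$ be the minimum of $\tau$ and the first time at
which $\rho=n$. Up to $\tau_n$ we have $R\ge|D|\ge e^{-n}$, so all stochastic integrals have
bounded integrands.

By \eqref{GH} and $H\ge\rho$, we have $\Pb(\tau_n<\tau)\le H(x,y)/n$. By \eqref{sub},
\[
\E H^{-1}_{\tau_n}\ge\frac1{32}\Big(\E s^{-2}_{\tau_n}-\omega(|x|+|y|)^2\Big).
\]
Now $H^{-1}_{\tau_n}\le\omega(\sup_{t\le T}|X_t-Y_t|)$. On $\{\tau_n=\tau\}$ we have
$s^{-2}_{\tau_n}\ge\omega(|X_T|)^2$, because either $R_\tau=r_0$ or $\tau=T$. Letting
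$n\to\infty$ gives \eqref{main}.
\end{proof}

\section{Weak and strong well-posedness}\label{S4}

\subsection{Weak well-posedness for the model drift}
We keep the assumption \eqref{standing}.

\begin{lemma}\label{compact}
Let $b_n=\vartheta_nb_*$, where $0\le\vartheta_n\le1$ and $\vartheta_n=1$ outside $B_{1/n}$.
Let $(X^n,Y^n,W^n)$ be pairs with drift $b_n$ from $(x_n,y_n)\to(x,y)$. Then a subsequence
converges in law to a pair with drift $b_*$ from $(x,y)$.
\end{lemma}
\begin{proof}
For $t'<t\le T$, \eqref{bsize} and H\"older's inequality give
\[
\Big|\int_{t'}^tb_n(X^n_\sigma)\,d\sigma\Big|
\le(t-t')^{1/3}\Big(\int_0^T|X^n_\sigma|^{-3/2}d\sigma\Big)^{2/3},
\]
and the same holds for $Y^n$. By \eqref{occ} the triples are tight. By Fatou's lemma, any
limit also satisfies \eqref{occ}.

The field $\theta_\delta b_*$ is bounded and continuous. For large $n$ we have
$|b_n-\theta_\delta b_*|\le\delta^{1/2}|x|^{-3/2}$. Hence
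\[
\E\Big|X^n_t-x_n-W^n_t-\int_0^t(\theta_\delta b_*)(X^n_\sigma)\,d\sigma\Big|
\le C_t\,\delta^{1/2}.
\]
Let $n\to\infty$ and then $\delta\to0$. This shows that $X$ solves \eqref{sde}. The argument
for $Y$ is the same.
\end{proof}

\begin{proposition}\label{weak}
Let $b=b_*$ with $r_0$ small. There is a pair from every $(x,y)$, and uniqueness in law holds
from every $x$. Every weak solution reaches the origin in finite time almost surely.
\end{proposition}
\begin{proof}
\emph{Existence.} Apply Lemma \ref{compact} to the smooth drifts $\theta_{1/n}b_*$.

\emph{Uniqueness in law.} By \eqref{hls},
$\|b\cdot\nabla\Rl g\|_{3/2}\lesssim\|b\|_2\|g\|_{3/2}$, and $\|b\|_2$ is small when $r_0$ is.
Let $\lambda>0$ and $f\in C_c^\infty$. A Neumann series gives $u\in W^{2,3/2}$ with
$\lambda u-\mathcal Lu=f$.

This $u$ is bounded and smooth off the origin, and $|u(x)-u(0)|\le C|x|^{2/3}$. Since
$|b|\le|x|^{-1}$, the rescaled interior gradient estimate on $B_{|x|/2}(x)$ gives
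$|\nabla u(x)|\le C|x|^{-1/3}$ for $|x|\le1$. So the bounded smooth function
$u_\delta=u(0)+\theta_\delta\,(u-u(0))$ satisfies
\[
|(\lambda-\mathcal L)u_\delta-f|\le C\delta^{-4/3}1_{B_\delta}\le C\delta^{1/6}|x|^{-3/2}.
\]
Let $X$ be any weak solution, with filtration $(\mathcal F_t)$. Apply It\^o's formula to
$e^{-\lambda\sigma}u_\delta(X_{t+\sigma})$, and let $\delta\to0$ using \eqref{occ}. We obtain
\[
\E\Big[\int_0^\infty e^{-\lambda\sigma}f(X_{t+\sigma})\,d\sigma\,\Big|\,\mathcal F_t\Big]
=u(X_t).
\]
The function $u$ does not depend on the solution. By uniqueness of Laplace transforms and
induction on the number of times, this identity determines all finite dimensional
distributions of $X$.

\emph{Hitting the origin.} Let $x\ne0$. Let $\tau_0$ and $\tau_L$ be the first times at which
$|X|$ equals $0$ and $L>|x|$. By \eqref{bsize}, $\mathcal L|x|^2\ge1$, so $\E\tau_L\le L^2$.

By \eqref{dabs}, $|X|$ is a one dimensional diffusion until $\tau_0$. Its scale function $S$
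has $S'(r)=c\,r^{-1}\log^{-4}(1/r)$ for $r\le r_0$, and $S'(r)=c'/r$ for $r\ge2r_0$, with
$c,c'>0$. So we may normalize $S(0)=0$, and $S(\infty)=\infty$. Then
$\Pb(\tau_L<\tau_0)=S(|x|)/S(L)$, which tends to $0$ as $L\to\infty$.
\end{proof}

\subsection{Strong well-posedness in $L^{2,1}$}
Let $b\in L^{2,1}$, and put $\mathcal Tg=b\cdot\nabla\Rl g$. Write $b=b_1+b_2$ with
$b_2\in C_c^\infty$. By \eqref{ker}, $\|\nabla G_\lambda\|_{2,\infty}\lesssim1$ and
$\|\nabla G_\lambda\|_1\lesssim\lambda^{-1/2}$. So \eqref{lor} and Minkowski's inequality give
\begin{equation}\label{small}
\|\mathcal T\|_{L^1\to L^1}+\|\mathcal T\|_{L^{2,1}\to L^{2,1}}
+\big\||b|*|\nabla G_\lambda|\big\|_\infty
\lesssim\|b_1\|_{2,1}+\lambda^{-1/2}\|b_2\|_\infty .
\end{equation}
Choose $b_2$, and then $\lambda\ge1$, so that the left side is at most $\frac1{10}$. Constants
in this subsection may depend on $\lambda$.

\begin{lemma}\label{green}
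Let $X$ be a weak solution and let $f\in L^{2,1}$. Put $u=\Rl(I-\mathcal T)^{-1}f$. Then
\begin{equation}\label{ito}
du(X)=(\lambda u-f)(X)\,dt+\nabla u(X)\cdot dW .
\end{equation}
If $f\ge0$, then
\begin{equation}\label{kry}
\E\int_0^\infty e^{-\lambda t}f(X_t)\,dt\lesssim\|f\|_{2,1}.
\end{equation}
If also $f\in L^1\cap L^\infty$, then for $0<\delta\le\frac12$,
\begin{equation}\label{log}
\E\int_0^\infty e^{-\lambda t}f(X_t)\,dt
\lesssim\log\frac1\delta\,\big(\|f\|_1+\delta^2\|f\|_\infty\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\tau_n$ be the minimum of $n$ and the first time at which $\int_0^t|b(X)|=n$. Let $\mu_n$
be the expected occupation measure of $X$ up to $\tau_n$. For $g\in C_c^\infty$, It\^o's
formula for $\Rl g$ and \eqref{c1} give $|\int g\,d\mu_n|\le C_n\|g\|_{2,1}$.

It follows that $\mu_n(U)\le C_n|U|^{1/2}$ for open sets $U$, and hence for Borel sets. By
\eqref{lor}, $\int|g|\,d\mu_n\le C_n\|g\|_{2,1}$ for all $g\in L^{2,1}$. By density and
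\eqref{c1}, It\^o's formula therefore extends to $\Rl g$ for every $g\in L^{2,1}$. The choice
$g=(I-\mathcal T)^{-1}f$ gives \eqref{ito}.

By \eqref{ito}, the left side of \eqref{kry} is at most $2\|u\|_\infty$. So \eqref{kry}
follows from \eqref{c1}. For \eqref{log}, split $G_\lambda$ at $|x|=\delta$. By \eqref{ker},
\[
\|u\|_\infty\le\|G_\lambda1_{B_\delta^c}\|_\infty\|g\|_1+\|G_\lambda1_{B_\delta}\|_2\|g\|_2
\lesssim\log\frac1\delta\,\big(\|f\|_1+\delta\|f\|_{2,1}\big).
\]
Now apply \eqref{lor}.
\end{proof}

The following proof combines Zvonkin's transformation \cite{Zv} with the logarithmic
functional of \cite{CD,CJ}.

\begin{proof}[\textbf{Proof of Theorem \ref{T2}}]
\emph{Weak existence.} Take $b_n\in C_c^\infty$ with $b_n\to b$ in $L^{2,1}$, and let $X^n$ be
the corresponding solutions. By \eqref{small}, the bound \eqref{kry} holds for $X^n$ uniformly
in large $n$. So for every $\tilde b\in C_c^\infty$,
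\[
\E\sup_{t\le T}\Big|X^n_t-x-W_t-\int_0^t\tilde b(X^n_\sigma)\,d\sigma\Big|
\le C_T\|b_n-\tilde b\|_{2,1}.
\]
Taking $\tilde b$ close to $b$ shows that $(X^n,W)$ is tight. A limit satisfies \eqref{kry}
for continuous compactly supported $f$, and then for all $f$ by the argument in Lemma
\ref{green}. Let $n\to\infty$ and then $\tilde b\to b$. This shows that the limit solves
\eqref{sde}.

\emph{Pathwise uniqueness.} Let $g=(I-\mathcal T)^{-1}b$ and $u=\Rl g$, componentwise, and put
$S=\nabla u$. Since $u=\Rl(b+b\cdot\nabla u)$, \eqref{small} gives $\|S\|_\infty\le\frac12$.

For a pair from $(x,x)$, put $Z=X-Y+u(X)-u(Y)$. Then $|Z|\sim|X-Y|$, and \eqref{ito} gives
\[
dZ=\lambda\big(u(X)-u(Y)\big)dt+\big(S(X)-S(Y)\big)dW .
\]
By It\^o's formula,
\begin{equation}\label{logZ}
\E\log\Big(1+\frac{|Z_t|^2}{\delta^2}\Big)\lesssim
t+\E\int_0^t\frac{|S(X)-S(Y)|^2}{\delta^2+|X-Y|^2}\,d\sigma .
\end{equation}
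Fix $\eta>0$. Approximating $g$ by test functions and using \eqref{c1}, we can write
$S=S_1+S_2$, where $S_2$ is Lipschitz and $\|S_1\|_\infty+\|\nabla S_1\|_2\le\eta$.

Let $S_1^\delta$ be a mollification of $S_1$ at scale $\delta$, and let $\mathcal M$ be the
Hardy--Littlewood maximal operator. The standard pointwise inequality for the smooth function
$S_1^\delta$ gives, for all $x,y$,
\[
|S_1(x)-S_1(y)|\lesssim(\delta+|x-y|)\big(h(x)+h(y)\big),\qquad
h=\mathcal M|\nabla S_1^\delta|+\delta^{-1}|S_1-S_1^\delta| .
\]
Here $\|h\|_2\lesssim\eta$ and $\|h\|_\infty\lesssim\eta/\delta$. Apply \eqref{log} with
$f=h^2$. The right side of \eqref{logZ} is then at most
$C_\eta t+Ce^{\lambda t}\eta^2\log(1/\delta)$.

Divide by $\log(1/\delta)$ and let $\delta\to0$. Fatou's lemma gives
$\Pb(Z_t\ne0)\le Ce^{\lambda t}\eta^2$. As $\eta$ is arbitrary, $X=Y$. The Yamada--Watanabe
theorem now provides the strong solution.
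\end{proof}

\section{Nonuniqueness and nonexistence results}\label{S5}

In both examples we produce pairs whose starting points merge while their paths stay apart.
We then pass to the limit and apply Lemma \ref{cherny}.

\subsection{Time independent drift in the plane}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
Part (1) is contained in Proposition \ref{weak}. That proposition also gives pairs from
$(0,y_n)$ with $0\ne y_n\to0$. By Lemma \ref{compact}, a subsequence converges in law to a
pair $(X,Y,W)$ from $(0,0)$.

The functionals in \eqref{main} are bounded and continuous. Hence
\[
\E\,\omega\Big(\sup_{t\le T}|X_t-Y_t|\Big)\ge\frac1{32}\E\,\omega(|X_T|)^2
\qquad\text{for all }T>0 .
\]
By \eqref{occ}, the right side is positive for almost every $T$. The left side is
nondecreasing in $T$, so it is positive for every $T>0$. Thus pathwise uniqueness fails from
$0$ on every interval $[0,T]$. By Lemma \ref{cherny}, no solution from $0$ is strong on any
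such interval.

Now let $x\ne0$. Run a weak solution from $x$ until it reaches the origin, which happens in
finite time by Proposition \ref{weak}. Then continue with an independent copy of $(X,Y,W)$,
concatenating the Brownian increments. The result is a pair from $(x,x)$ whose two components
differ with positive probability. Lemma \ref{cherny} applies for some $T$, so no solution from
$x$ is strong.
\end{proof}

\subsection{Self-similar drift in all dimensions}
Write $\xi=(z,\xi')\in\C\times\R^{d-2}$ and $r=|z|$. Fix
$\psi\in C_c^\infty(\R^{d-2};[0,1])$ equal to $1$ on the unit ball, and take $\psi=1$ if
$d=2$.

For $0<h<\frac14$, let $\phi_h:[0,\infty)\to[0,1]$ be smooth and supported in $[h,2]$. We
require $\phi_h=1$ on $[2h,1]$, and $|\phi_h^{(j)}(r)|\lesssim r^{-j}$ for $j=1,2$. For
$0<\eta\le1$ set
\[
\kappa(\xi)=\eta\,\phi_h(r)\,\psi(\xi'),\qquad V(\xi)=\big(i\kappa(\xi)/\bar z,\ 0\big).
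\]
Then $V\in C_c^\infty$, $\operatorname{div}V=0$ and $\xi\cdot V=0$.

In the variables $\tau=\log t$ and $\xi_\tau=X_t/\sqrt t$, equation \eqref{sde} becomes
\begin{equation}\label{ss}
d\xi=\big(V(\xi)-\tfrac12\xi\big)d\tau+d\widetilde W,\qquad\tau\in\R,
\end{equation}
where $d\widetilde W_\tau=t^{-1/2}dW_t$. The standard Gaussian measure $\mathfrak g$ is
invariant for \eqref{ss}.

We regard $D\in\C\setminus\{0\}$ as the vector $(D,0)\in\R^d$. The generator of \eqref{ss}
together with its linearization is
\[
\G_0=\tfrac12\Delta_\xi+\big(V-\tfrac12\xi\big)\cdot\nabla_\xi
+\big((\nabla V)D-\tfrac12D\big)\cdot\nabla_D .
\]
We use the corrector of Lemma \ref{corrector} in its limiting form on the diagonal:
\[
Q=\frac{z\overline D}{\bar zD},\qquad P=i\kappa Q,\qquad
F=\log|D|-\frac12\re P+\frac\kappa2\im P-\frac1{16}\re(P^2).
\]
The function $F-\log|D|$ is bounded and smooth. It is compactly supported in $\xi$ and
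homogeneous of degree zero in $D$.

\begin{lemma}\label{lin}
One can choose $\eta$ and $h$ so that $\G_0F\ge g(\xi)$ for a bounded Borel function $g$ with
$\int g\,d\mathfrak g\ge1$.
\end{lemma}
\begin{proof}
Constants in this proof depend only on $d$. For $2h<r<1$ we have $(\nabla V)D/D=-P/r^2$.
There $\arg z$ has drift $\kappa/r^2$ and quadratic variation $d\tau/r^2$. Hence, for
$m=1,2$,
\[
\G_0\log|D|=-\frac{\re P}{r^2}-\frac12,\qquad
\G_0Q^m=\frac{2Q^m}{r^2}\big[-m^2+im(\kappa+\im P)\big].
\]
Derivatives in $\xi'$ fall only on $\psi$ and contribute $O(1)$. Therefore, up to errors
$O(\kappa^3r^{-2}+1)$,
\[
r^2\G_0F=-\re P+\big[\re P+\kappa\im P+(\im P)^2\big]-\kappa\im P+\tfrac12\re(P^2)
=\tfrac12\kappa^2 ,
\]
where the error is measured after division by $r^2$. Fix $\eta$ so small that
$\G_0F\ge\kappa^2/(4r^2)-C$ for $2h<r<1$.

For $r\in[h,2h]\cup[1,2]$, the bounds on $\phi_h$ give $|\G_0F|\le Cr^{-2}$. For $r<h$ and
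for $r>2$ we have $\G_0F=-\frac12$. So we may take
\[
g=\frac{\kappa^2}{4r^2}1_{\{2h<r<1\}}-\frac C{r^2}1_{\{h\le r\le2h\}}-C .
\]
Its Gaussian mean is at least $c\,\eta^2\log\frac1{2h}-C'$ with $c>0$. This exceeds $1$ when
$h$ is small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T4}}]
Fix $V$ as in Lemma \ref{lin}. Note that $|b(t,x)|\le\|V\|_\infty t^{-1/2}$.

\emph{Step 1: existence and uniqueness in law.} Let $(\xi_\tau)_{\tau\in\R}$ be a stationary
solution of \eqref{ss} with marginal $\mathfrak g$. Put $X_t=\sqrt t\,\xi_{\log t}$ and
$W_t=\int_{-\infty}^{\log t}e^{\tau/2}d\widetilde W_\tau$. The equation holds between any two
positive times, and $X_t\to0$ in probability as $t\to0$. Since $b$ is integrable in time,
$(X,W)$ is a weak solution from $0$.

Conversely, any weak solution from $0$ gives a solution of \eqref{ss} with
$|\xi_\tau|\le|W_t|/\sqrt t+2\|V\|_\infty$. So its marginals are tight. Let $\Pi_\tau$ be the
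semigroup of \eqref{ss}, and let $f\in C_c^\infty$. The operator $V\cdot\nabla$ is
antisymmetric in $L^2(\mathfrak g)$. The Gaussian Poincar\'e inequality therefore gives
$\Pi_\tau f\to\int f\,d\mathfrak g$ in $L^2(\mathfrak g)$ as $\tau\to\infty$. By interior
parabolic estimates, the convergence is locally uniform.

Let $\tau_0\to-\infty$ in $\E f(\xi_\tau)=\E(\Pi_{\tau-\tau_0}f)(\xi_{\tau_0})$. We find that
every $\xi_\tau$ has law $\mathfrak g$. The coefficients of \eqref{ss} are Lipschitz, so this
determines the law of the process.

\emph{Step 2: solutions do not synchronize.} Let $\xi$ be the stationary solution. For
$\tau\ge0$, let $\xi_\tau-D_\tau$ be the solution of \eqref{ss} with the same noise and with
$D_0=1\in\C$. The last $d-2$ components of the two solutions agree, and
\[
\dot D=V(\xi)-V(\xi-D)-\tfrac12D .
\]
Hence $0<|D_\tau|\le1+4\|V\|_\infty$.

By Taylor's formula and $|\nabla_DF|\le C/|D|$, the drift of $F(\xi,D)$ differs from $\G_0F$
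by at most $K|D|$, for some constant $K>0$. Lemma \ref{lin} gives
\[
\E F(\xi_\tau,D_\tau)-\E F(\xi_0,D_0)\ge\tau-K\int_0^\tau\E|D_\sigma|\,d\sigma .
\]
The left side is bounded above uniformly in $\tau$. So there are times $\tau_n\to\infty$ with
$\E|D_{\tau_n}|\ge1/(2K)$.

\emph{Step 3: a pair from the origin.} Let $t_n=e^{-\tau_n}$. Let $(X^n,W^n)$ be the weak
solution built in Step 1 from the shifted process $\xi_{\tau_n+\cdot}$. Put
\[
Y^n_t=\begin{cases}
X^n_t-\sqrt{t_n}\,D_0,&t\le t_n,\\
X^n_t-\sqrt t\,D_{\tau_n+\log t},&t\ge t_n .
\end{cases}
\]
Then $Y^n$ solves the equation after time $t_n$. So, for all $t$,
\[
\Big|Y^n_t-W^n_t-\int_0^tb(\sigma,Y^n_\sigma)\,d\sigma\Big|\le(1+4\|V\|_\infty)\sqrt{t_n}.
\]
The paths $X^n-W^n$ and $Y^n-W^n$ are uniformly $\frac12$-H\"older continuous, so the triples
are tight. By dominated convergence, $\int_0^tb(\sigma,X_\sigma)\,d\sigma$ is a continuous
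functional of the path. Hence every limit is a pair from $(0,0)$.

Since $|X^n_1-Y^n_1|=|D_{\tau_n}|$ is bounded, the limit satisfies
$\E|X_1-Y_1|\ge1/(2K)$. The drift is invariant under parabolic scaling. So for each $T>0$
there is a pair from $(0,0)$ with $\Pb(X_T\ne Y_T)>0$. Lemma \ref{cherny} completes the proof.
\end{proof}

\end{document}
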